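# Exponential parallel repetition for all multiplayer games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the parallel repetition conjecture for multiplayer games. For every finite one-round game with value less than 1, with any number of players, any question distribution and any predicate, the value of the $n$-fold repetition decays exponentially in $n$. More strongly, the probability of winning a $\mathrm{val}(G)+\delta$ fraction of the copies is at most $e^{-cn}$. For a fixed number of question tuples, $1/c$ is polynomial in $1/\delta$ and the answer length. We also show that, in contrast to Raz's two-player theorem, the rate must depend on the size of the question set, already for four players with constant-size answers.

## 1. Introduction

In a $k$-player game $G$, a verifier draws a question tuple $q=(q_1,\dots,q_k)$ from a finitely supported distribution $\mu$. Player $i$ sees $q_i$ and returns an answer $a_i$ from a finite set $A_i$. The players win if a predicate $\mathrm{Acc}(q,a_1,\dots,a_k)\in\{0,1\}$ equals 1. The value $\mathrm{val}(G)$ is the largest winning probability.

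In $G^{\otimes n}$ the verifier draws $n$ independent tuples. Each player sees all $n$ of their own questions and returns $n$ answers, and the players must win every copy. Strategies are classical, so we may take them to be deterministic.

The parallel repetition conjecture, originating in [FRS94], states that $\mathrm{val}(G)<1$ implies $\mathrm{val}(G^{\otimes n})\le e^{-c(G)n}$ for some $c(G)>0$.

### Previous results

Raz [Raz98] proved the conjecture for two players. Holenstein [Hol09] simplified the proof, and Rao [Rao11] proved a concentration bound.

For general games with $k\ge3$, the only known bound is Verbitsky's [Ver96], which shows $\mathrm{val}(G^{\otimes n})\to0$ using the density Hales–Jewett theorem. The rate obtained from [Pol12] is of inverse-Ackermann type; see [She26] for recent primitive recursive bounds for that theorem. This route cannot give exponential decay, because there are line-free sets of inverse-polynomial density.

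Better bounds were known for special classes.

| Class of games | Decay | Source |
|---|---|---|
| Connected question distributions | exponential | [DHVY17] |
| Projection games | exponential | [BBKLM24] |
| The GHZ game and certain 3-XOR games | exponential | [BKM23, BBKLM25] |
| All $k$-player XOR games | exponential | [BM26] |
| GHZ question support, any predicate | $\exp(-n^{\Omega(1)})$ | [LLM26] |
| Playerwise connected games; three players with binary questions | $n^{-\Omega(1)}$ | [GHMRZ22, GMRZ22] |
| Pairwise connected, with no marginal Abelian embeddings | $1/\log\cdots\log n$ | [BBKLMM25] |

In particular, the conjecture was open even for three players with one-bit questions.

### New results

Write
$$N=|\mathrm{supp}\,\mu|,\qquad \ell=\max\Big\{1,\ \sum_{i=1}^k\ln|A_i|\Big\}.$$

**Theorem 1.** For every game $G$, every $\delta\in(0,1]$, every $n\ge 1$ and every strategy for $G^{\otimes n}$,
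$$\Pr\big[\text{at least }(\mathrm{val}(G)+\delta)n\text{ copies are won}\big]\le e^{-cn},
\qquad c=\left(\frac{\delta^2}{17N^N\ell}\right)^{10^{2^N}}.$$
In particular, taking $\delta=1-\mathrm{val}(G)$ proves the parallel repetition conjecture for all games.

The threshold $\mathrm{val}(G)$ is sharp, since the players can play the copies independently. The exponential concentration bound is new even for the GHZ game, where the best previous bound was $\exp(-n^{\Omega(1)})$ [LLM26].

By a union bound, the theorem also tolerates a linear amount of communication. If a helper who sees all the questions broadcasts $t$ bits, the probability above is at most $2^te^{-cn}$.

For one natural class of games, the dependence on $N$ can be removed. The class includes all number-on-forehead games with independent inputs.

**Theorem 2.** Suppose the verifier draws $s$ independent finite random variables, and each player sees a fixed subset of them. Then the bound of Theorem 1 holds with $c=(\delta/(7\ell))^{10^{2^s}+1}$.

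Raz's rate depends only on the value and the answer length. One might hope for the same with more players, but this is false.

**Theorem 3.** There are absolute constants $\varepsilon,\beta>0$ and $M$ such that, for every $n$, some four-player game $G$ with answer sets of size at most $M$ satisfies
$$\mathrm{val}(G)\le1-\varepsilon\qquad\text{and}\qquad \mathrm{val}(G^{\otimes n})\ge\beta.$$

### The idea

Regard the answer of player $i$ to question $x$ as a variable. Its *scope* is the set $B$ of question tuples $q$ with $q_i=x$. View the input to the repeated game as a string whose letters are question tuples. The strategy computing this variable cannot distinguish between letters of $B$.

We eliminate a variable with minimal scope $B$. The verifier supplies its value instead, as the best response to a few simulated plays of the other variables. We arrange that, on a constant fraction of the coordinates, each simulation runs on the true input with every letter of $B$ replaced by a fixed letter $d\in B$. A simulated variable with scope $C\ni d$ then cannot distinguish between letters of $B\cup C$.

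So one variable is traded for many variables with strictly larger scopes. After fewer than $2^N$ steps all strategies are constant, and constant strategies gain nothing from repetition.

Several ingredients have antecedents.

- Conditionally independent copies are used in [HHR16] and in the gluing argument of Braverman and Minzer [BM26]. From the latter we take the plan of adding players while making progress in a finite order.
- Insensitive functions, and the passage from $B,C$ to $B\cup C$, come from proofs of the density Hales–Jewett theorem, especially Austin's [Aus11].
- Best responses to samples are standard for free games [AIM14].
- Random restrictions with a random rate are used for parallel repetition in [BBKLMM25].

The proofs of Theorems 1 and 2 use only the standard facts in the next section.

## 2. Preliminaries

All random variables have finite range, and logarithms are natural. We write $\mathrm{KL}$ for relative entropy and $\mathrm{TV}$ for total variation distance. We use the chain rule, the data processing inequality, and Pinsker's inequality $2\,\mathrm{TV}^2\le \mathrm{KL}$. They have two consequences that we use repeatedly.

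First, if $P,P^0$ are distributions on a space on which $X$ and $Z$ are defined, then
$$\mathbb E_{z\sim P_Z}\,\mathrm{KL}\big(P_{X|Z=z}\,\|\,P^0_{X|Z=z}\big)\le \mathrm{KL}(P\|P^0).\tag{1}$$

Second, if $P$ has marginals $P_1,\dots,P_n$ and $D=\mathrm{KL}(P\|\nu_1\times\dots\times\nu_n)$, then
$$\sum_j2\,\mathrm{TV}(P_j,\nu_j)^2\le D,\qquad\text{hence}\qquad\sum_j\mathrm{TV}(P_j,\nu_j)\le\sqrt{nD/2}.\tag{2}$$

Also, conditioning a distribution on an event of probability $p$ gives a distribution at relative entropy $\ln(1/p)$ from the original.

**Lemma 4 (empirical best response).** Let $g_1,\dots,g_M:A\to[0,1]$ be independent random functions, where $M\ge m$ and $\ln|A|\le L$. Put $F(a)=\frac1M\sum_i\mathbb E g_i(a)$, and let $\hat a$ maximize $\sum_i g_i$. Then
$$\mathbb E F(\hat a)\ge\max_aF(a)-\sqrt{L/(2m)}.$$

*Proof.* Put $\hat F=\frac1M\sum_ig_i$. For $\theta>0$, Hoeffding's lemma gives $\mathbb E e^{\theta(\hat F(a)-F(a))}\le e^{\theta^2/(8m)}$. Summing over $a$ and applying Jensen's inequality,
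$$\mathbb E\max_a(\hat F-F)(a)\le\inf_{\theta>0}\Big(\frac L\theta+\frac\theta{8m}\Big)=\sqrt{L/(2m)}.$$
Hence, for every $a$,
$$F(a)=\mathbb E\hat F(a)\le\mathbb E\hat F(\hat a)\le\mathbb E F(\hat a)+\sqrt{L/(2m)}.\qquad\square$$

Ties between maximizers are always broken by a fixed order on the alphabet.

## 3. Independent sources: proof of Theorem 2

This case shows the method in its simplest form. It is not needed for Theorem 1.

Let $u=(u_1,\dots,u_s)$ have the product distribution $\mu$. Write $u[B]$ for the sources indexed by $B\subseteq[s]$, and use the same notation for sequences of $n$ such tuples.

Let $\mathcal F$ be a nonempty family of subsets of $[s]$ that is closed under taking subsets. For each $C\in\mathcal F$ there is a player who sees $u[C]$ and answers in a set $A_C$. We allow a different payoff function $V_j(u,(a_C)_C)\in[0,1]$ in each coordinate $j\in[n]$, each with one-shot value at most $v$. The *score* of a repeated strategy is the sum of its $n$ payoffs.

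**Claim.** Let $T\ge\max\{6,\sum_C\ln|A_C|\}$ be an integer. For every repeated strategy $(f_C)$ and every random input $X$ with $\mathrm{KL}(P_X\|\mu^n)=D<\infty$,
$$\mathbb E\,\mathrm{score}\le(v+2/T)n+T^{10^{|\mathcal F|}}D.\tag{3}$$

*Proof.* We use induction on $|\mathcal F|$. If $\mathcal F=\{\emptyset\}$, the answers are constant. By (2), the expected score is at most $vn+\sqrt{nD/2}\le vn+n/T+TD$.

Otherwise let $B$ be a maximal member of $\mathcal F$, let $\bar B=[s]\setminus B$, and put $m=T^5$. Draw $X^1,\dots,X^m$ so that $X,X^1,\dots,X^m$ are i.i.d. given $X[B]$. Put $Z=(X^r[\bar B])_{r\le m}$.

For each value of $Z$ we define new games as follows.

- Remove player $B$.
- For each $C\in\mathcal F\setminus\{B\}$ and $r\in[m]$, add a player who sees $u[C\cap B]$ and gives an answer $a_C^r\in A_C$.
- In coordinate $j$, use the payoff $V_j$ with the missing answer $a_B$ replaced by
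$$\hat a=\arg\max_{a\in A_B}\sum_{r=1}^m V_j\big((u[B],X^r_j[\bar B]),\,a,\,(a^r_C)_{C\ne B}\big).$$

Under any one-shot strategy, $\hat a$ is a function of $u[B]$, so the new games have value at most $v$. By maximality $C\cap B\ne B$. After merging players with equal views, the family is therefore $\mathcal F\setminus\{B\}$. The total log-size of the answer sets is at most $(m+1)T\le T^7$.

The old players keep their strategies. Player $(C,r)$ answers $f_C(X^r[C])$, which for fixed $Z$ is a function of $X[C\cap B]$.

Condition on $X[B]$. Then the old answers of player $B$ are fixed, and $X$ is a fresh sample from the distribution of the $X^r$. By Lemma 4, the expected payoff in each coordinate drops by at most $\sqrt{T/(2m)}\le T^{-2}$.

Now compare with the same experiment started from $X\sim\mu^n$, in which $Z$ is independent of $X$. By the chain rule, the relative entropy between the two experiments is at most $(m+1)D$. So (1) gives $\mathbb E_Z\mathrm{KL}(P_{X|Z}\|\mu^n)\le T^6D$.

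Apply the induction hypothesis with parameter $T^7$ for each value of $Z$, and average. The original expected score is at most
$$(v+2T^{-7}+T^{-2})n+T^{7\cdot10^{|\mathcal F|-1}+6}D,$$
which implies (3). $\square$

To prove Theorem 2, let $\mathcal F$ consist of all subsets of $[s]$, merging players and adding players with a single possible answer as needed. Take $T=\lceil6\ell/\delta\rceil\le7\ell/\delta$. Suppose the event of winning at least $(\mathrm{val}(G)+\delta)n$ copies has probability $e^{-D}>0$, and let $X$ be the input conditioned on it. Then (3) gives
$$T^{10^{2^s}}D\ge(\delta-2/T)n\ge n/T,$$
as required. $\square$

## 4. Eliminating a variable in a general game

### 4.1 Systems

In this section $Q$ is any set of size $N\ge1$. For $C\subseteq Q$, a function on $Q^n$ is **$C$-insensitive** if its value never changes when one letter of the input that lies in $C$ is replaced by another letter of $C$. Equivalently, it depends only on the string obtained by replacing every letter of $C$ by a symbol $*$. A $Q$-insensitive function is constant.

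Let $\mathcal F$ be a nonempty family of nonempty subsets of $Q$ that is closed under taking supersets. A **system** $\Gamma$ on $(Q,\mathcal F)$ consists of:

- for each $C\in\mathcal F$, a variable $a_C$ with *scope* $C$, taking values in a finite nonempty set $A_C$;
- for each $q\in Q$, a payoff $V_q:\prod_CA_C\to[0,1]$ that depends only on the variables $a_C$ with $q\in C$.

The *length* of $\Gamma$ is $\sum_C\ln|A_C|$, and its *value* is
$$\mathrm{val}(\Gamma)=\max_a\frac1N\sum_{q\in Q}V_q(a).$$

When constructing systems we allow any number of variables with a given scope. Several such variables are merged by taking the product of their alphabets. A scope with no variable gets a one-element alphabet.

A **strategy** on the coordinates $[n]$ is a family $f=(f_C)_{C\in\mathcal F}$ in which $f_C:Q^n\to A_C^n$ is $C$-insensitive. Its score at $x\in Q^n$ is
$$S_f(x)=\sum_{j=1}^nV_{x_j}\big((f_C(x)_j)_{C\in\mathcal F}\big).$$

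For a random $X\in Q^n$, let $\Delta(X)$ be the relative entropy of its law from the uniform distribution on $Q^n$. The same definitions apply to any finite coordinate set $K$. If $K$ is empty, the score and $\Delta$ are zero.

### 4.2 The elimination lemma

**Lemma 5.** Let $\Gamma$ be a system on $(Q,\mathcal F)$ of length at most $L$. Let $B\neq Q$ be an inclusion-minimal member of $\mathcal F$, let $m\ge1$ be an integer, and put
$$b=|B|,\qquad\rho=b^{-b},\qquad\gamma=\rho/m.$$
There is a system $\Gamma'$ on $(Q,\mathcal F\setminus\{B\})$, of length at most $(1+Nm)L$ and with $\mathrm{val}(\Gamma')\le\mathrm{val}(\Gamma)$, that has the following property.

Let $f$ be a strategy for $\Gamma$ on $[n]$, and let $X\in Q^n$ be random with $\Delta(X)=D$. Then there is a random variable $Z$, jointly distributed with $X$, that determines a set $K\subseteq[n]$ and a strategy $f^Z$ for $\Gamma'$ on $K$, such that:

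**(a)** $\mathbb E|K|\le\gamma n$;

**(b)** $\mathbb E_z\,\Delta(X_K\mid Z=z)\le(1+Nm)D$;

**(c)** $\mathbb E\,S_{f^Z}(X_K)\ge\gamma\big(\mathbb E\,S_f(X)-5n\sqrt{L/m}-3N\sqrt{nD}\big)$.

*Proof.* We write payoffs as $V_q(a,h)$, where $a$ is the value of $a_B$ and $h$ lists the other variables. Entries of $h$ on which $V_q$ does not depend may be omitted.

**Step 1: the new system.** Keep all variables except $a_B$. For each $d\in B$, each $r\in[m]$ and each $C\in\mathcal F\setminus\{B\}$ containing $d$, add a variable $a_C^{d,r}$ with alphabet $A_C$ and scope $B\cup C$. Since $B$ is minimal, $B\cup C\ne B$, so this scope belongs to $\mathcal F\setminus\{B\}$. That family is still closed under supersets.

Define a function of the new variables by
$$\hat a=\arg\max_{a\in A_B}\ \sum_{d\in B}\sum_{r=1}^mV_d\big(a,(a_C^{d,r})_C\big).\tag{4}$$
For $q\notin B$ let $V'_q=V_q$. For $q\in B$ let $V'_q=V_q(\hat a,(a_C)_{C\ne B})$. This is allowed because the scope of every new variable contains $B$.

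The length is at most $(1+bm)L$. Any assignment for $\Gamma'$ gives an assignment for $\Gamma$ with the same payoffs, by setting $a_B=\hat a$. So $\mathrm{val}(\Gamma')\le\mathrm{val}(\Gamma)$.

**Step 2: the experiment.** Let $Y$ be $X$ with every letter of $B$ replaced by $*$. Proceed as follows.

1. Draw $\lambda_1,\dots,\lambda_n,t\in[m]$ uniformly, independently of each other and of $X$. Put
$$R=\{j:\lambda_j<t\},\qquad J=\{j:\lambda_j=t\},\qquad U=(\lambda,t,Y,X_R).$$
2. For each $d\in B$, independently draw $W^d\in Q^J$ from the conditional law of $X_J$ given $U$. Write $W=(W^d)_{d\in B}$.
3. For each $d\in B$ and $r\in[m]$, independently draw $X^{d,r}\in Q^n$ from the conditional law of $X$ given $U$ and $X_J=W^d$.
4. Form $K\subseteq J$. A coordinate $j\in J$ with $Y_j=*$ is put in $K$ exactly when $W_j^d=d$ for all $d\in B$. A coordinate $j\in J$ with $Y_j\ne*$ is put in $K$ using an independent coin of probability $\rho$.

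Items 2–4 use fresh randomness and see $X$ only through $U$. Therefore
$$X\text{ is independent of }\big(W,(X^{d,r})_{d,r},K\big)\text{ given }U.\tag{5}$$

With $\bar K=[n]\setminus K$, define
$$Z=\big(\lambda,\ t,\ K,\ X_{\bar K},\ (X^{d,r}_{\bar K})_{d,r}\big).$$

**Step 3: the new strategy.** Let $\pi_d:Q\to Q$ send every letter of $B$ to $d$ and fix the other letters. We apply it to strings letter by letter. Then
$$X_K^{d,r}=\pi_d(X_K).\tag{6}$$
Indeed, let $j\in K$. If $X_j\in B$, then $X_j^{d,r}=W_j^d=d$. Otherwise $X_j^{d,r}=Y_j=X_j$.

For a fixed value of $Z$ and every $x\in Q^K$, define
$$f^Z_C(x)=f_C(x,X_{\bar K})_K,\qquad f^Z_{C,d,r}(x)=f_C\big(\pi_d(x),X^{d,r}_{\bar K}\big)_K.$$
The first function is $C$-insensitive. The second is $(B\cup C)$-insensitive, because $d\in C$ implies $\pi_d(B\cup C)\subseteq C$. So $f^Z$ is a strategy for $\Gamma'$.

By (6), on input $X_K$ and in coordinate $j\in K$, this strategy gives $a_C$ the value $f_C(X)_j$ and gives $a_C^{d,r}$ the value $f_C(X^{d,r})_j$.

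**Step 4: proof of (a).** Fix $U$ and $j\in J$. If $Y_j\ne*$, then $\Pr[j\in K\mid U]=\rho$. If $Y_j=*$, put $p_{j,d}=\Pr[X_j=d\mid U]$ for $d\in B$. These numbers sum to 1, so by the AM–GM inequality,
$$\Pr[j\in K\mid U]=\prod_{d\in B}p_{j,d}\le\rho.$$
Since $\mathbb E|J|=n/m$, (a) follows.

**Step 5: proof of (b).** Let $P$ be the law of the whole experiment. Let $P^0$ be its law when $X$ is uniform on $Q^n$, with the conditional laws in items 2 and 3 also taken from the uniform distribution. Put
$$D_1=\mathbb E\,\mathrm{KL}\big(P_{X_J|U}\|P^0_{X_J|U}\big),\qquad D_2=\mathbb E\,\mathrm{KL}\big(P_{X|U,X_J}\|P^0_{X|U,X_J}\big),$$
with expectations under $P$. The chain rule gives $D_1+D_2\le D$. Each pair $(U,W^d)$ has the same law as $(U,X_J)$. A second use of the chain rule therefore gives
$$\mathrm{KL}(P\|P^0)=D+bD_1+bmD_2\le(1+Nm)D.$$

Now work under $P^0$ and fix $\lambda,t$. The columns $\big(X_j,(X_j^{d,r})_{d,r},\mathbf 1_{j\in K}\big)$ are independent over $j$. For $j\in J$ we have $P^0[j\in K\mid X_j=q]=\rho$ for every $q\in Q$. So under $P^0$, the string $X_K$ is uniform on $Q^K$ given $Z$. Now (b) follows from (1).

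**Step 6: two error terms.** For $j\in J$ with $Y_j=*$, let $\tau_j$ be the total variation distance between $(p_{j,d})_{d\in B}$ and the uniform distribution on $B$. For all other $j$, put $\tau_j=0$.

For fixed $\lambda$, consider the $m$ conditional relative entropies, one for each value of $t$, that are averaged in $D_1$. By the chain rule their sum is $\mathbb E\,\mathrm{KL}(P_{X|Y}\|P^0_{X|Y})\le D$. Thus $D_1\le D/m$.

The distribution $P^0_{X_J|U}$ is a product, uniform on $B$ at the starred coordinates. So (2) gives $\mathbb E\sum_{j\in J}2\tau_j^2\le D/m$. By Cauchy–Schwarz and $\mathbb E|J|=n/m$,
$$\mathbb E\sum_{j\in J}\tau_j\le\frac1m\sqrt{nD/2}.\tag{7}$$

Next, write $h_j(x)=(f_C(x)_j)_{C\ne B}$. This takes at most $e^L$ values. For $j\in J$ define
$$\sigma_j=\sigma_j(U,X_J)=\mathrm{TV}\big(P_{h_j(X)\mid U,X_J},\ P_{h_j(X)\mid U,X_j}\big).$$

Fix $j$ and condition on $j\in J$, that is, on $\lambda_j=t$. The variables $t$ and $(\lambda_i)_{i\ne j}$ remain uniform and independent of each other and of $X$. Fix $(\lambda_i)_{i\ne j}$, and let $J_u=\{i\ne j:\lambda_i=u\}$. By Pinsker's inequality and the chain rule for mutual information, the conditional expectation of $2\sigma_j^2$ is at most
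$$\frac1m\sum_{u=1}^mI\big(h_j(X);X_{J_u}\ \big|\ Y,X_j,X_{J_1},\dots,X_{J_{u-1}}\big)\le\frac{H(h_j(X))}m\le\frac Lm.$$
Put $\eta=\sqrt{L/(2m)}$. Then $\mathbb E[\sigma_j\mid j\in J]\le\eta$, and so
$$\mathbb E\sum_{j\in J}\sigma_j\le\frac{n\eta}m.\tag{8}$$

**Step 7: proof of (c).** Let $\varphi_j$ be the payoff of $f$ on $X$ in coordinate $j$. Let $\varphi'_j$ be the payoff of $f^Z$ on $X_K$ in coordinate $j$ if $j\in K$, and let $\varphi'_j=0$ otherwise. We claim that for every value of $U$ and every $j\in J$,
$$\mathbb E[\varphi'_j\mid U]\ge\rho\Big(\mathbb E[\varphi_j\mid U]-(b+2)\tau_j-\eta-6\,\mathbb E[\sigma_j\mid U]\Big).\tag{9}$$

If $Y_j\ne*$, then $\varphi'_j=\mathbf 1_{j\in K}\varphi_j$ and the coin is independent, so (9) holds.

Suppose $Y_j=*$, and abbreviate $p_d=p_{j,d}$. If some $p_d$ is zero, then $\tau_j\ge1/b$ and the right side of (9) is at most zero. So assume that all $p_d$ are positive.

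Since $f_B$ is $B$-insensitive, $a^*=f_B(X)_j$ is determined by $U$. For $a\in A_B$ define
$$F(a)=\frac1b\sum_{d\in B}\mathbb E\big[V_d(a,h_j(X))\mid U,\ X_j=d\big],$$
$$F_W(a)=\frac1b\sum_{d\in B}\mathbb E\big[V_d(a,h_j(X^{d,1}))\mid U,\ W\big].$$
By the definition of $\tau_j$, for every fixed $a$,
$$\big|\mathbb E[V_{X_j}(a,h_j(X))\mid U]-F(a)\big|\le\tau_j.\tag{10}$$

Fix a value of $W$ for which $j\in K$, that is, $W_j^d=d$ for all $d\in B$. Given $U$ and $W$, the copy $X^{d,1}$ has law $P_{X\mid U,X_J=W^d}$. So by the definition of $\sigma_j$, for every $a$,
$$|F_W(a)-F(a)|\le\bar\sigma,\qquad\text{where }\bar\sigma=\frac1b\sum_{d\in B}\sigma_j(U,W^d).\tag{11}$$

Given $U$ and $W$, the $bm$ random functions $a\mapsto V_d(a,h_j(X^{d,r}))$ are independent, and their average has mean $F_W$. By Step 3, the value $\hat a$ computed by (4) in coordinate $j$ maximizes their sum. Lemma 4 gives
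$$\mathbb E[F_W(\hat a)\mid U,W]\ge F_W(a^*)-\eta.\tag{12}$$

We have $\varphi'_j=V_{X_j}(\hat a,h_j(X))$ and $\varphi_j=V_{X_j}(a^*,h_j(X))$. By (5), further conditioning on $W$ and $\hat a$ does not change the law of $X$ given $U$. Applying (10), then (11) and (12), then (10) again,
$$\begin{aligned}
\mathbb E[\varphi'_j\mid U,W]&\ge\mathbb E[F(\hat a)\mid U,W]-\tau_j\\
&\ge F(a^*)-\tau_j-\eta-2\bar\sigma\\
&\ge\mathbb E[\varphi_j\mid U]-2\tau_j-\eta-2\bar\sigma.
\end{aligned}$$

Write $\Pr[j\in K\mid U]=\rho w$, where $w=\prod_d(bp_d)\le1$. Averaging over $W$,
$$\mathbb E[\varphi'_j\mid U]\ge\rho w\big(\mathbb E[\varphi_j\mid U]-2\tau_j-\eta\big)-2\,\mathbb E[\mathbf 1_{j\in K}\bar\sigma\mid U].\tag{13}$$

It remains to estimate $w$ and the last term. First,
$$w\ge\prod_d\min\{1,bp_d\}\ge1-\sum_d\max\{0,1-bp_d\}=1-b\tau_j.$$
Second, AM–GM gives $\prod_{d'\ne d}p_{d'}\le(b-1)^{-(b-1)}\le3b\rho$, where $0^0=1$. Since the $W^d$ are independent copies of $X_J$ given $U$,
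$$\mathbb E[\mathbf 1_{j\in K}\bar\sigma\mid U]=\frac1b\sum_{d\in B}\Big(\prod_{d'\ne d}p_{d'}\Big)\mathbb E[\mathbf 1_{X_j=d}\,\sigma_j\mid U]\le3\rho\,\mathbb E[\sigma_j\mid U].$$
Substituting these two estimates into (13), and using $w,\varphi_j\in[0,1]$, proves (9).

Finally, sum (9) over $j\in J$ and take expectations. Since $J$ is independent of $X$, we have $\mathbb E\sum_{j\in J}\varphi_j=\mathbb E S_f(X)/m$. With (7) and (8),
$$\mathbb E\,S_{f^Z}(X_K)\ge\frac\rho m\Big(\mathbb E\,S_f(X)-(b+2)\sqrt{nD/2}-7n\eta\Big).$$
As $b+2\le3N$ and $7\eta\le5\sqrt{L/m}$, this proves (c). $\square$

### 4.3 Eliminating all variables

**Proposition 6.** Let $\Gamma$ be a system on $(Q,\mathcal F)$ of length $L$, and let $T\ge\max\{6N^N,L\}$ be an integer. For every $n\ge0$, every strategy $f$ and every random $X\in Q^n$,
$$\mathbb E\,S_f(X)\le\Big(\mathrm{val}(\Gamma)+\frac2T\Big)n+T^{10^{|\mathcal F|}}\Delta(X).$$

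*Proof.* Write $v=\mathrm{val}(\Gamma)$ and $D=\Delta(X)$. We use induction on $|\mathcal F|$.

If $\mathcal F=\{Q\}$, the strategy is constant. By (2),
$$\mathbb E\,S_f(X)\le vn+\sqrt{nD/2}\le vn+n/T+TD.$$

Otherwise, apply Lemma 5 to a minimal member of $\mathcal F$ with $m=T^5$. Then $1+Nm\le T^6$ and $1/\gamma\le T^6$, and $\Gamma'$ has length at most $T^7$. Put $\kappa=10^{|\mathcal F|-1}\ge10$.

For each value of $Z$, apply the induction hypothesis with parameter $T^7$ to $\Gamma'$, the strategy $f^Z$ and the conditional law of $X_K$. Averaging and using (a) and (b),
$$\mathbb E\,S_{f^Z}(X_K)\le(v+2T^{-7})\gamma n+T^{7\kappa+6}D.$$
Combine this with (c) and divide by $\gamma$:
$$\mathbb E\,S_f(X)\le(v+2T^{-7}+5T^{-2})n+3N\sqrt{nD}+T^{7\kappa+12}D.$$
By AM–GM,
$$3N\sqrt{nD}\le n/T+\tfrac94N^2TD\le n/T+T^3D.$$
Since $T\ge6$ and $\kappa\ge10$, we have $2T^{-7}+5T^{-2}\le1/T$ and $T^3+T^{7\kappa+12}\le T^{10\kappa}$. This completes the induction. $\square$

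## 5. Proof of Theorem 1

Let $N=|\mathrm{supp}\,\mu|$ again, put $v=\mathrm{val}(G)$, and fix a strategy for $G^{\otimes n}$. Suppose the event of winning at least $(v+\delta)n$ copies has probability $e^{-D}>0$. Let $X\in(\mathrm{supp}\,\mu)^n$ be the sequence of question tuples conditioned on this event, so that $\mathrm{KL}(P_X\|\mu^n)=D$. We must show that $D\ge cn$.

Put
$$\alpha=\frac\delta{4N},\qquad Q=\{q:\mu(q)\ge\alpha\},\qquad T=\Big\lceil\frac{16N^N\ell}{\delta^2}\Big\rceil,\qquad\Lambda=T^{10^{2^N-1}}.$$
The tuples outside $Q$ have total $\mu$-probability at most $\delta/4$. In particular, $Q$ is nonempty.

**The system.** For each player $i$ and each question $x$ of that player occurring in $Q$, take a variable $a_{i,x}\in A_i$ with scope $\{q\in Q:q_i=x\}$. Let $\mathcal F$ consist of all nonempty subsets of $Q$, and let
$$V_q=\mu(q)\,\mathrm{Acc}(q,a_{1,q_1},\dots,a_{k,q_k}).$$
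This system $\Gamma$ has length at most $N\ell\le T$ and value at most $v/|Q|$.

**Restriction to uniform questions.** Given $X$, put each $j$ in a set $K$ independently, with probability $\alpha/\mu(X_j)$ if $X_j\in Q$ and probability 0 otherwise. Let $Z=(K,X_{\bar K})$.

If $X$ had law $\mu^n$, then $X_K$ would be uniform on $Q^K$ given $Z$. Hence (1) gives
$$\mathbb E_z\,\Delta(X_K\mid Z=z)\le D.$$

For fixed $Z$, define a strategy for $\Gamma$ on $K$ as follows. Given $y\in Q^K$, compute $a_{i,x}$ by running player $i$'s strategy on their questions in $(y,X_{\bar K})$ and keeping the answers in $K$. Player $i$ sees only the $i$th component of each tuple, so this function is insensitive on the scope of $a_{i,x}$.

On input $X_K$, the payoff in coordinate $j\in K$ is $\mu(X_j)$ if copy $j$ of $G$ is won, and 0 otherwise. By (2), the expected score is
$$\alpha\sum_j\Pr[\text{copy }j\text{ is won and }X_j\in Q]\ \ge\ \alpha\Big((v+\delta)n-\frac{\delta n}4-\sqrt{nD/2}\Big).\tag{14}$$

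Also by (2), $\mathbb E|K|\le\alpha|Q|n+\sqrt{nD/2}$. Apply Proposition 6 for each value of $Z$ and average. The expected score is at most
$$\Big(\frac v{|Q|}+\frac2T\Big)\mathbb E|K|+\Lambda D\ \le\ \alpha vn+\frac{\alpha\delta n}4+2\sqrt{nD/2}+\Lambda D,\tag{15}$$
where we used $2N/T\le\delta/4$.

Comparing (14) and (15),
$$\frac{2n}T\le\frac{\delta^2n}{8N}=\frac{\alpha\delta n}2\le3\sqrt{nD}+\Lambda D.$$
If $D<n/(T\Lambda)$, then both terms on the right are less than $n/T$, because $\Lambda\ge T^{10}$ and $T\ge16$. This is a contradiction. Since $T\le17N^N\ell/\delta^2$, we conclude that
$$D\ge\frac n{T\Lambda}\ge T^{-10^{2^N}}n\ge cn.\qquad\square$$

## 6. Both size parameters are necessary

### 6.1 Answer length

It is known that the rate must depend on $\ell$ even when $N=3$ [HHR16]. For completeness, here is a version of that example.

Let $n$ be divisible by 3. The question tuple is a uniformly random unit vector $e_i\in\{0,1\}^3$. Each player answers with an index $j\in[n]$ and a subset of $[n]$ of size $n/3$. On $e_i$, the players win if their indices agree, their sets partition $[n]$, and the common index lies in the set of player $i$.

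In a perfect strategy, the three answers to question 0 would give pairwise disjoint sets of size $n/3$ that all omit a common index. This is impossible, so the value is at most $2/3$.

In the repeated game, let each player answer in copy $j$ with $j$ and the set of positions where they received a 1, provided this set has size $n/3$. They win every copy whenever each $e_i$ occurs $n/3$ times. This has probability at least $(n+1)^{-2}$.

Here $\ell=\Theta(n)$, so no rate better than $O(\log\ell/\ell)$ is possible. The polynomial dependence on $\ell$ in Theorem 1 is therefore optimal up to its degree.

### 6.2 Question set: proof of Theorem 3

We use two published results.

**Feige–Verbitsky [FV02].** There are constants $v_0<1$ and $\beta>0$ such that for every $n$, some two-player game $G_0$ has $\mathrm{val}(G_0)\le v_0$ and $\mathrm{val}(G_0^{\otimes n})\ge\beta$.

**Assignment testers [DR06, Din07].** There are $\varepsilon_0\in(0,1]$ and a finite alphabet $\Sigma$ with the following property. For every nonempty set $S\subseteq\{0,1\}^r$, there is a finite list of constraints, each on two variables, over $r$ Boolean input variables and some auxiliary $\Sigma$-valued variables, such that:

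- every input in $S$ has an extension satisfying all the constraints;
- every extension of an input at relative Hamming distance $\theta$ from $S$ violates at least an $\varepsilon_0\theta$ fraction of the constraints.

Fix $n$ and the corresponding game $G_0$. Encode the answers of each player with a binary code $E$ of relative distance at least $1/2$ and common length $h$, such as a Hadamard code. For a question pair $(x,y)$, let $S_{xy}\subseteq\{0,1\}^{2h}$ consist of the strings $(E(a),E(b))$ for accepted answer pairs $(a,b)$.

**The four-player game.** The verifier draws $(x,y)$ as in $G_0$, a uniform position $i\in[h]$, and a uniform constraint $e$ of the tester for $S_{xy}$. If $S_{xy}$ is empty, it uses a dummy constraint and rejects whatever the answers are. It picks one of two tests with equal probability, and then a variable $w$:

- in the *constraint test*, $w$ is a random one of the two variables of $e$;
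- in the *input test*, $w$ is input position $i$ of a random one of the two blocks.

The four players receive, respectively,
$$(x,i),\qquad(y,i),\qquad(x,y,e,\text{type of test}),\qquad(x,y,w).$$
Players 1 and 2 each return a bit. Player 3 returns values for the variables of $e$, and player 4 returns a value for $w$. All answer sets have constant size.

The constraint test checks that player 3's values satisfy $e$ and agree with player 4 on $w$. The input test checks that player 4 agrees with player 1 if $w$ is in the first block, and with player 2 otherwise.

**The value is bounded away from 1.** Fix a strategy. The answers of players 1 and 2 define strings $u_x,u'_y\in\{0,1\}^h$. Decode each to a nearest codeword. This gives a strategy for $G_0$, which loses with probability at least $1-v_0$.

Take a pair $(x,y)$ on which it loses and for which $S_{xy}$ is nonempty. Every member of $S_{xy}$ has a block different from the decoded codeword. That block is at relative distance at least $1/4$ from the player's string. So $(u_x,u'_y)$ is at distance at least $1/8$ from $S_{xy}$.

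Player 4's answers define an assignment to the tester's variables. If its input part is at distance at least $1/16$ from $(u_x,u'_y)$, the input test rejects with probability at least $1/16$. Otherwise the input part is at distance at least $1/16$ from $S_{xy}$, and the constraint test rejects with probability at least $\varepsilon_0/32$. Hence
$$\mathrm{val}(G)\le1-(1-v_0)\varepsilon_0/64.$$

**The repeated value is at least $\beta$.** Fix an optimal strategy for $G_0^{\otimes n}$, with answers $a_j,b_j$ in copy $j$. Player 1 can compute every $a_j$ and answers with the requested bit of $E(a_j)$. Player 2 does the same with $E(b_j)$.

Players 3 and 4 see all the pairs $(x_j,y_j)$, so they can compute both $a_j$ and $b_j$. When this pair is accepted, they answer according to the lexicographically first satisfying extension of $(E(a_j),E(b_j))$. The four players then win all $n$ copies whenever the strategy for $G_0^{\otimes n}$ does. $\square$

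## 7. Open questions

The constant in Theorem 1 is triply exponentially small in $N$, and we have not tried to optimize it. It is far too weak for the application to Turing machine lower bounds in [MR21]. We do not know whether the dependence of $1/c$ on $\ell$ can be made linear, whether Theorem 3 holds with three players, or whether Theorem 1 extends to entangled players.

## References

- [AIM14] S. Aaronson, R. Impagliazzo, D. Moshkovitz. AM with multiple Merlins. CCC 2014.
- [Aus11] T. Austin. Deducing the density Hales–Jewett theorem from an infinitary removal lemma. *J. Theoret. Probab.* 24, 2011.
- [BBKLM24] A. Bhangale, M. Braverman, S. Khot, Y. P. Liu, D. Minzer. Parallel repetition of $k$-player projection games. APPROX/RANDOM 2024.
- [BBKLM25] A. Bhangale, M. Braverman, S. Khot, Y. P. Liu, D. Minzer. Parallel repetition for 3-player XOR games. STOC 2025.
- [BBKLMM25] A. Bhangale, M. Braverman, S. Khot, Y. P. Liu, D. Minzer, K. Mittal. An analytical approach to parallel repetition via CSP inverse theorems. arXiv:2511.03083.
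- [BKM23] M. Braverman, S. Khot, D. Minzer. Parallel repetition for the GHZ game: exponential decay. FOCS 2023.
- [BM26] M. Braverman, D. Minzer. Parallel repetition for $k$-player XOR games. arXiv:2610.30455.
- [DHVY17] I. Dinur, P. Harsha, R. Venkat, H. Yuen. Multiplayer parallel repetition for expanding games. ITCS 2017.
- [Din07] I. Dinur. The PCP theorem by gap amplification. *J. ACM* 54, 2007.
- [DR06] I. Dinur, O. Reingold. Assignment testers: towards a combinatorial proof of the PCP theorem. *SIAM J. Comput.* 36, 2006.
- [FRS94] L. Fortnow, J. Rompel, M. Sipser. On the power of multi-prover interactive protocols. *Theoret. Comput. Sci.* 134, 1994.
- [FV02] U. Feige, O. Verbitsky. Error reduction by parallel repetition—a negative result. *Combinatorica* 22, 2002.
- [GHMRZ22] U. Girish, J. Holmgren, K. Mittal, R. Raz, W. Zhan. Parallel repetition for all 3-player games over binary alphabet. arXiv:2202.06826.
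- [GMRZ22] U. Girish, K. Mittal, R. Raz, W. Zhan. Polynomial bounds on parallel repetition for all 3-player games with binary inputs. arXiv:2204.00858.
- [HHR16] J. Hązła, T. Holenstein, A. Rao. Forbidden subgraph bounds for parallel repetition and the density Hales–Jewett theorem. arXiv:1604.05757.
- [Hol09] T. Holenstein. Parallel repetition: simplification and the no-signaling case. *Theory Comput.* 5, 2009.
- [LLM26] Y. P. Liu, S. Lovett, K. Mittal. Improved parallel repetition for GHZ-supported games via spreadness. arXiv:2602.09290.
- [MR21] K. Mittal, R. Raz. Block rigidity: strong multiplayer parallel repetition implies super-linear lower bounds for Turing machines. ITCS 2021.
- [Pol12] D. H. J. Polymath. A new proof of the density Hales–Jewett theorem. *Ann. of Math.* 175, 2012.
- [Rao11] A. Rao. Parallel repetition in projection games and a concentration bound. *SIAM J. Comput.* 40, 2011.
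- [Raz98] R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27, 1998.
- [She26] S. Shelah. HJ numbers revisited. arXiv:2607.14732.
- [Ver96] O. Verbitsky. Towards the parallel repetition conjecture. *Theoret. Comput. Sci.* 157, 1996.
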